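\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
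\newcommand{\bK}{\mathbf K}
\newcommand{\be}{\mathbf e}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\pair}[1]{\langle #1\rangle}
\renewcommand{\Re}{\mathrm{Re}}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The refined Gan--Gross--Prasad formula for $\Sp_{2n}\times\Mp_2$]{The refined Gan--Gross--Prasad formula for $\Sp_{2n}\times\Mp_2$ via Miyawaki liftings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field and let $n\geq2$. We prove Xue's refinement of the Gan--Gross--Prasad conjecture for Fourier--Jacobi periods on $\Sp_{2n}\times\Mp_2$, for all tempered cuspidal representations. We construct a kernel on $\Sp_{2n}\times\Sp_{2n}$ by Fourier--Jacobi descent from a residual representation of $\Mp_{4n+2}$, and use it to compare the Fourier--Jacobi period of a cuspidal representation with the Whittaker coefficient of the generic member of its packet. The corresponding identity of local relative characters is proved at all places, including the archimedean ones. When $F=\Q$ and $n=2$, this gives an unconditional central value formula for the Fourier--Jacobi coefficients of Siegel cusp forms.
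\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Gan, Gross and Prasad conjectured that the Bessel and Fourier--Jacobi periods of cusp forms on classical groups detect the nonvanishing of central Rankin--Selberg $L$-values \cite{GGP}. Following Ichino and Ikeda \cite{II}, Xue refined the conjecture for $\Sp_{2n}\times\Mp_{2m}$ to an exact formula for the square of the period \cite{Xue}.

The analogous formula for unitary groups has been proved by Boisseau, Lu and Xue \cite{BLX}. Much less is known for symplectic groups. The implication from the period to the $L$-value was studied in \cite{GJR,Yamana,Haan}. The exact formula is known for $n=m=1$, and for $(n,m)=(2,1)$ when the representation of $\Sp_4$ is endoscopic \cite{Qiu,Xue}. For $m=0$ it is the conjecture of Lapid and Mao on Whittaker coefficients \cite{LM}, recently proved by Lapid, Mao and Morimoto \cite{LMM}.

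The case $m=1$ governs the Fourier--Jacobi coefficients of Siegel cusp forms of degree two. Paul, Pitale, Saha and Schmidt assumed it for $n=2$ and derived a formula for the Petersson norms of the associated forms of half-integral weight \cite{PPSS}. In this paper we prove the case $m=1$ for every $n\geq2$.

Let $G=\Sp_{2n}$ over a number field $F$. Let $U$ be the unipotent radical of a parabolic subgroup with Levi subgroup $\GL_1^{n-1}\times\SL_2$, and put $R=U\rtimes\SL_2$. Let $\pi$ and $\sigma$ be irreducible cuspidal representations of $G(\A)$ and $\Mp_2(\A)$, with $\sigma$ genuine. Multiplying the forms in $\sigma$ by theta functions and a generic character gives a space $\sigma\otimes\nu$ of functions on $[R]$; see Subsection~\ref{ss:theta}. The Fourier--Jacobi period is
\[
\cP(\varphi,\xi)=\int_{[R]}\varphi(r)\overline{\xi(r)}\,dr\qquad(\varphi\in\pi,\ \xi\in\sigma\otimes\nu).
\]
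Assume that $\pi$ and $\sigma$ are tempered at every place. For a finite set $S$ of places, put
\begin{equation}\label{eq:alpha}
\alpha_S(\varphi_1,\varphi_2;\xi_1,\xi_2)=\int^*_{R(F_S)}\pair{r\varphi_1,\varphi_2}\,\overline{\pair{r\xi_1,\xi_2}}\,dr.
\end{equation}
The pairings are Petersson products. The integral converges absolutely for $n=2$, and its regularization for $n>2$ is recalled in Subsection~\ref{ss:conv}. Let $\pi_1\boxplus\dots\boxplus\pi_k$ be the transfer of $\pi$ to $\GL_{2n+1}$, with each $\pi_i$ cuspidal. Let $\tau$ be the Waldspurger lift of $\overline\sigma$ to $\mathrm{PGL}_2$, normalized as in Subsection~\ref{ss:theta}. Put
\[
\Delta^S=\prod_{i=1}^n\zeta_F^S(2i),\qquad
\cL^S=\frac{L^S(1/2,\pi\times\tau)}{L^S(1,\pi,\Ad)\,L^S(1,\tau,\Ad)}.
\]

\begin{thm}\label{thm:main}
Let $n\geq2$, and let $\pi$ and $\sigma$ be tempered at every place. For every sufficiently large finite set $S$ of places, and all $\varphi\in\pi$ and $\xi\in\sigma\otimes\nu$ that are spherical outside $S$,
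\[
|\cP(\varphi,\xi)|^2=2^{-k}\,\Delta^S\,\cL^S\cdot\zeta_F^S(2)^{-1}\,\alpha_S(\varphi,\varphi;\xi,\xi).
\]
\end{thm}

The factor $\zeta_F^S(2)^{-1}$ is the Tamagawa volume of $\prod_{v\notin S}R(\mathcal O_v)$. Thus Theorem~\ref{thm:main} is Xue's conjecture for $\Sp_{2n}\times\Mp_2$. It imposes no condition on the ramification or on the archimedean components beyond temperedness. The proof uses Arthur's classification \cite{Arthur} and the Whittaker formula of \cite{LMM}. We do not treat $m\geq2$.

The proof starts from a residual representation of $\Mp_{4n+2}$ attached to $\sigma$, which is an analogue of an Ikeda lift of degree $2n+1$. The theta components of its first Fourier--Jacobi coefficient are functions on $\Sp_{4n}$, and we restrict them to $G\times G$. We then apply $\cP$ in one variable and the Whittaker integral in the other. One order of integration gives the square of the period. The other gives the central $L$-value times the square of a Whittaker coefficient. To compare the local factors, we show that they have the same integral against the Plancherel measure, and we separate the tempered parameters by a globalization argument.

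Several ingredients have a history. The comparison of two periods through a kernel follows the use of the theta correspondence by Waldspurger, by Mao and Rallis \cite{MR}, and by Furusawa and Morimoto \cite{FM}. In that setting Gan and Wan derived identities of relative characters from Plancherel formulas \cite{GW}. Liftings defined by restricting an Ikeda lift are the Miyawaki liftings of Ikeda \cite{Ikeda06} and Atobe \cite{Atobe}, and residual kernels of this kind were introduced by Ginzburg \cite{Ginzburg}. The descents of our residual representations are studied in \cite{GJS,Liu}, which contain results close to Propositions~\ref{prop:odd} and~\ref{prop:steps}. For Hermitian Ikeda lifts, the passage from odd to even degree through theta components is carried out in \cite{Takeda}. The globalization is of the type used in \cite{BS} and \cite[\S~16]{SV}.

Section~\ref{sec:prelim} fixes conventions and states the results we quote. Section~\ref{sec:kernel} constructs the kernel and studies its Fourier coefficients. Section~\ref{sec:periods} computes its Whittaker and Fourier--Jacobi periods. Section~\ref{sec:local} proves the local identity, and Section~\ref{sec:global} deduces Theorem~\ref{thm:main}. Section~\ref{sec:Q} treats Siegel cusp forms of degree two.

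\subsection*{Notation}

Let $\A$ be the adele ring of $F$, and fix a nontrivial character $\psi$ of $F\backslash\A$. For an algebraic group $H$, put $[H]=H(F)\backslash H(\A)$ and $H_S=H(F_S)$, where $F_S=\prod_{v\in S}F_v$. Adelic groups carry Tamagawa measures. Their local factors are defined by rational gauge forms and the self-dual measures on the $F_v$.

We work with smooth vectors, and tensor products are completed at the archimedean places. An automorphic function is a smooth function of uniform moderate growth on an automorphic quotient. A continuous linear map between restricted tensor products is \emph{factorizable} if it is a multiple of a tensor product of local maps. A finite place is \emph{good} if its residue characteristic is odd, $\psi$ and $\sigma$ are unramified there, and the chosen bases and gauge forms are unimodular there. The representation $\sigma$ is always tempered.

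\section{Preliminaries}\label{sec:prelim}

\subsection{Symplectic groups and Jacobi subgroups}

Let $V$ be a symplectic space over $F$. We lift $\Sp(V)(F)$ and unipotent subgroups to the metaplectic group $\Mp(V)(\A)$ in the usual way. A \emph{frame} is a linearly independent sequence of pairwise orthogonal vectors in $V$. For an isotropic subspace $X$, or a frame spanning it, put $V_X=X^\perp/X$. Let $P(X)$ be the stabilizer of $X$ and $U(X)$ its unipotent radical. We view $V_X$ as a subspace of $V$ by choosing an isotropic subspace $X^*$ dual to $X$.

For $a\neq0$ and $v\in a^\perp$, define
\[
h_a(v):u\longmapsto u+\pair{a,u}v+\pair{v,u}a,\qquad z_a(t)=h_a(ta).
\]
The $h_a(v)$ form the Heisenberg group $H(a)=U(Fa)$, with center $z_a$. The stabilizer of $a$ is the Jacobi group $J(a)=H(a)\rtimes\Sp(V_a)$.

For a frame $\bx=(x_1,\dots,x_r)$, put
\[
R(\bx)=\{g\in\Sp(V)\mid gx_i\in x_i+Fx_1+\dots+Fx_{i-1}\text{ for all }i\}.
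\]
Thus $R(\varnothing)=\Sp(V)$. For $r\geq1$, the group $R(\bx)$ maps onto the Jacobi group of $x_r$ in $V_{(x_1,\dots,x_{r-1})}$. Let $\lambda_i(g)$ be the coefficient of $x_i$ in $gx_{i+1}$, and put $\lambda=\lambda_1+\dots+\lambda_{r-1}$.

Let $W$ have dimension $2n$, with a frame $(e_1,\dots,e_n)$. We take $G=\Sp(W)$, $\be=(e_1,\dots,e_{n-1})$ and $R=R(\be)$.

\subsection{Fourier--Jacobi coefficients and theta functions}\label{ss:theta}

Let $\omega$ be the Weil representation of the double cover of $J(a)(\A)$ in which $z_a(t)$ acts by $\psi(t)$, and let $\theta(\Phi)=\theta(\,\cdot\,,\Phi)$ be the theta function of $\Phi\in\omega$. Let $Q\subset V_a$ be isotropic. The mixed model realizes $\Phi$ as a Schwartz function
\[
y\longmapsto\Phi[y]=(h_a(y)\Phi)[0]\qquad(y\in Q^*(\A))
\]
with values in the Weil representation for $(V_a)_Q$. We have $\theta(1,\Phi)=\sum_{y\in Q^*}\theta(1,\Phi[y])$. The map $\Phi\mapsto\Phi[0]$ is invariant under $h_a(Q)$ and $U(Q)$. The cover of $\GL(Q)$ acts on it by $\chi_\omega|\det|^{1/2}$, where $\chi_\omega$ is a genuine character given by Weil indices.

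At a good place, $\sigma_v$ is induced from $\chi_\omega^{-1}\chi_v$ with $\chi_v$ unramified and unitary. By Waldspurger \cite{Wald}, there is a tempered cuspidal representation $\tau$ of $\mathrm{PGL}_2(\A)$ with $\tau_v=\chi_v\boxplus\chi_v^{-1}$ at these places. This is the representation $\tau$ in Theorem~\ref{thm:main}.

For an automorphic function $f$ on $\Mp(V)$, put
\[
f^a(g)=\int_{F\backslash\A}f(z_a(t)g)\psi(-t)\,dt.
\]
On the Jacobi group we have the theta decomposition $f^a=\sum_if_i\otimes\theta(\Phi_i)$, where the $\Phi_i$ form an orthonormal basis and $f_i(g)=\int_{[H(a)]}f(hg)\overline{\theta(hg,\Phi_i)}\,dh$; see \cite{Ikeda94}. The space $\sigma\otimes\nu$ is obtained from $\sigma\otimes\omega$ by inflating from the Jacobi group of $e_{n-1}$ to $R$ and multiplying by $\psi\circ\lambda$. It is an irreducible representation of $R(\A)$.

\subsection{Packets and Whittaker coefficients}

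Let $N$ be a maximal unipotent subgroup of $G$ and $\psi_N$ a generic character of $[N]$. Put $\cW_\varphi(g)=\int_{[N]}\varphi(ug)\overline{\psi_N(u)}\,du$.

A cuspidal representation of $G(\A)$ has \emph{generic parameter} if its transfer to $\GL_{2n+1}$ is an isobaric sum of distinct self-dual cuspidal representations. Otherwise its Satake parameter at each unramified place $v$ has two eigenvalues with ratio $q_v$; see \cite{Arthur} and \cite[Lemma~4.1.1]{Taibi}. We use the following facts.

\begin{enumerate}
\item[(A1)] The cusp forms nearly equivalent to a representation with generic parameter form a multiplicity-free space. The local components of its constituents lie in the packets determined by the transfer \cite[Theorem~1.5.2]{Arthur}. One constituent is globally $\psi_N$-generic \cite{GRSbook}.
\item[(A2)] A tempered local packet $\Pi(\phi)$ has exactly one $\psi_N$-generic member $\pi_\phi^\circ$. If $\phi$ comes from a discrete parameter $\phi_M$ of a Levi subgroup, then $\bigoplus_{\delta\in\Pi(\phi_M)}\Ind\,\delta=\bigoplus_{\rho\in\Pi(\phi)}\rho$; see \cite{Arthur,AtobeGeneric}.
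\item[(A3)] The Plancherel density is constant on tempered packets. This follows from Harish-Chandra's formula over $\mathbb R$ and $\mathbb C$, and from \cite{BPfd} over $p$-adic fields. We write $d\mu$ for the Plancherel measure both on representations and on parameters.
\end{enumerate}

\begin{thm}[{\cite[Theorem~1.1]{LMM}}]\label{thm:LMM}
Let $\pi$ be tempered and cuspidal, and let $\pi^\circ$ be the globally $\psi_N$-generic representation nearly equivalent to $\pi$. For large $S$ and $\varphi_1,\varphi_2\in\pi^\circ$ spherical outside $S$,
\[
\cW_{\varphi_1}(1)\overline{\cW_{\varphi_2}(1)}=\frac{2^{1-k}\Delta^S}{L^S(1,\pi,\Ad)}\int^*_{N_S}\pair{u\varphi_1,\varphi_2}\overline{\psi_N(u)}\,du.
\]
\end{thm}

We regularize the last integral as in \cite[\S~2.14]{BPpl}. At archimedean places \cite{LMM} uses Jacquet integrals instead. The two forms are proportional by the uniqueness of Whittaker functionals. They agree on sections supported in the open cell, where the integral converges absolutely, and so they are equal.

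\section{Construction of the kernel}\label{sec:kernel}

We construct a space $\cE_m$ of automorphic functions on $\Mp_{2m}(\A)$ for every $m\geq1$.

\subsection{Odd degree}

Put $\cE_1=\sigma$. For $j\geq1$, consider the Eisenstein series on $\Mp_{4j+2}$ induced from
\[
\chi_\omega^{-1}\tau|\det|^{s_1}\otimes\dots\otimes\chi_\omega^{-1}\tau|\det|^{s_j}\otimes\sigma.
\]

\begin{prop}\label{prop:odd}
After multiplication by $(s_1-s_2-1)\cdots(s_{j-1}-s_j-1)(s_j-1)$, these series are holomorphic at $(j,j-1,\dots,1)$. Their values there form an irreducible representation $\cE_{2j+1}$, whose local components are the Langlands quotients. Its constant terms along the groups $H(a)$ vanish. For an isotropic plane $Q$, the constant term along $U(Q)$ is a nonzero factorizable map
\[
\cE_{2j+1}\longrightarrow\Ind_{P(Q)}\bigl(\chi_\omega^{-1}\tau|\det|^{-j}\otimes\cE_{2j-1}\bigr).
\]
\end{prop}

\begin{proof}
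The constant term along the inducing parabolic subgroup is a sum of intertwining operators $M(w,s)$. Each is a product of rank one operators with arguments $s_i\pm s_{i'}$ or $s_i$. The local operators converge for positive arguments, since $\tau$ and $\sigma$ are tempered. The unramified part of a rank one operator with argument $s$ is $L^S(s,\tau\times\tau)/L^S(s+1,\tau\times\tau)$, multiplied by $L^S(2s,\tau,\Ad)/L^S(2s+1,\tau,\Ad)$ for the arguments $s_i$. The operator is therefore holomorphic for $s>1$ and has a simple pole at $s=1$.

At $(j,\dots,1)$ all the arguments are at least $1$, with equality exactly for the simple roots. Hence only the longest $w$ contributes to the leading term, which is a nonzero multiple of the tensor product of the local long intertwining operators. The assertions follow, since an automorphic form is determined by its cuspidal components and the poles of an Eisenstein series are those of its constant terms \cite[I.3.4, IV.1]{MW}.
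\end{proof}

\subsection{Even degree}

Let $m$ be even, let $V$ have dimension $2m+2$, and let $x\in V$ be nonzero. Put $\cK_m=\cE_{m+1}\otimes\omega$ and
\[
\FJ(f\otimes\Phi)(g)=\int_{[H(x)]}f(hg)\,\theta(hg,\Phi)\,dh\qquad(g\in\Sp(V_x)(\A)).
\]
These are the theta components of the Fourier--Jacobi coefficient of index $\psi^{-1}$. We define $\cE_m=\FJ(\cK_m)$, and use the same letter for an element of $\cK_m$ and its image.

Let $v$ be good. By a \emph{degenerate principal series} we mean a representation of $\Mp_{2m}(F_v)$ induced from a unitary character of the Siegel parabolic subgroup, genuine exactly when $m$ is odd. For odd $m$, the representation $\cE_{m,v}$ has the Satake parameter of the series induced from $\chi_\omega^{-1}\chi_v$. It is a quotient of that series, which is unitary. The Fourier--Jacobi module of a degenerate principal series is a degenerate principal series of degree one less \cite[\S~2.3]{Atobe}. Hence, for every $m$, the $\Mp_{2m}(F_v)$-module $\cE_m$ is a quotient of a direct sum of copies of one degenerate principal series $D_m$.

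We need Atobe's description of the local Miyawaki lifting \cite[\S\S~1 and~3]{Atobe}.
\begin{enumerate}
\item[(M)] Let $r\leq r'$. Let $\rho$ be an irreducible unitary representation of $\Mp_{2r}(F_v)$, genuine exactly when $r+r'$ is odd, whose Langlands exponents are less than $1/2$. The maximal $\rho$-isotypic quotient of $D_{r+r'}$ is $\rho\boxtimes\rho'$ with $\rho'$ irreducible. If $r=r'$, then $\rho'\simeq\rho$.
\end{enumerate}

\subsection{Fourier coefficients}

For $a\neq0$ and $b\in a^\perp$, put
\[
f_{a,b}(g)=\int_{[H(a)]}f(h_a(v)g)\,\psi(-\pair{v,b})\,dv.
\]
We have $f_{\gamma a,\gamma b}(\gamma g)=f_{a,b}(g)$ for rational $\gamma$.

\begin{lem}\label{lem:small}
Let $f\in\cE_m$, and let $(a,b)$ be a frame spanning $Q$. Then $f_{a,b}$ is left invariant under $U(Q)(\A)$. It is therefore the Whittaker coefficient on $\GL(Q)$ of the constant term of $f$ along $U(Q)$.
\end{lem}

\begin{proof}
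Let $H'\subset\Sp(V_a)$ be the Heisenberg group of $b$. It suffices to prove invariance under $H'(\A)$. By strong approximation, it suffices to show that $H'(F_v)$ acts trivially on the Jacquet module of $D_m$ for the character $\psi(\pair{\,\cdot\,,b})$ of $H(a)(F_v)$, at one good place $v$.

Realize $D_m$ as the sections of a line bundle on the variety of Lagrangians. A Lagrangian containing $a$ is fixed by $H(a)$ and does not contribute. Every other $H(a)$-orbit contains a unique Lagrangian $Fa^*\oplus L$ with $L\subset V_a$. Its stabilizer is $h_a(L)$, so it contributes only if $b\in L$. Integration over the orbits thus embeds the Jacquet module in a space of sections over $\{L\mid b\in L\}$. The unipotent group $H'$ fixes each of these points and acts trivially on the fibers.
\end{proof}

\begin{lem}\label{lem:tower}
Let $f\in\cE_m$, let $(x,c,d)$ be a frame, and put $Q=Fc+Fd$. Write $f^x=\sum_if_i\otimes\theta(\Phi_i)$. For $y\in Q^*(\A)$, we have
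\[
(f_{c,d})^x(\,\cdot\,h_x(y))=\sum_i(f_i)_{c,d}\otimes\theta(\Phi_i[y])
\]
on the Jacobi group of $x$ in $V_Q$. The same holds with the index $\psi^{-1}$ on $z_x$.
\end{lem}

\begin{proof}
Integrate $f^x(\,\cdot\,h_x(y))$ on the left over $[h_x(Q)]$, and over $[H(c)\cap\Sp(V_x)]$ against the character defined by $d$. The first integration keeps one term of each theta series, and that term is invariant under the second group. This gives the right side.

The same groups contain all $h_c(v)$ with $v\perp c,x$. Integration over these elements gives $\sum_{s\in F}f_{c,d+sx}$, and it remains to integrate over $z_x$ and $h_x(td)$. By Lemma~\ref{lem:small}, the element $h_x(td)$ acts on $f_{c,d+sx}$ as $z_x(-st)$ does. Only $s=0$ survives, and this gives the left side.
\end{proof}

\begin{prop}\label{prop:steps}
\leavevmode
\begin{enumerate}
\item Let $m\geq3$, $f\in\cE_m$, and let $(c,d)$ be a frame spanning $Q$. The restriction of $f_{c,d}$ to $\Mp(V_Q)(\A)$ lies in $\cE_{m-2}$. For even $m$, this operation is induced by a factorizable map $\cK_m\to\cK_{m-2}$ with dense image.
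\item Let $m$ be even and $y\neq0$. Then $K\mapsto K^y|_{J(y)}$ is a nonzero factorizable map $\cK_m\to\cE_{m-1}\otimes\omega$.
\end{enumerate}
\end{prop}

\begin{proof}
For odd $m$, assertion (1) follows from Proposition~\ref{prop:odd} and Lemma~\ref{lem:small}, and the map is factorizable with dense image. For even $m$, Lemma~\ref{lem:tower} and the orthogonality of theta functions give
\[
\FJ(f\otimes\Phi)_{c,d}=\int_{Q^*(\A)}\FJ\bigl((h_x(y)f)_{c,d}\otimes\Phi[y]\bigr)\,dy.
\]
This map is factorizable. Letting $\Phi$ concentrate at $y=0$ shows that its image is dense.

For (2), let $K=f\otimes\Phi$ and $V_0=V_{(x,y)}$. Unfold $\theta(\Phi)$ in the mixed model for $Fy$. The theta component of $K^y$ attached to $\Phi'$ becomes
\[
\int_\A\int_{[U(Fx+Fy)]}f(ug\,h_x(sy^*))\,\theta(ug,\Phi[sy^*])\,\overline{\theta(ug,\Phi')}\,du\,ds.
\]
Put $p=y+x$ and $q=y-x$. The central character of the product of the two theta functions is trivial on $z_p$ and $z_q$, and nontrivial on $t\mapsto h_p(tq)$. We may thus pass to the Schr\"odinger model in which $h_q(V_0)$ acts by translations and evaluation at $0$ is invariant under $h_p(V_0)$ and $\Sp(V_0)$. This change of model is a partial Fourier transform, which turns $\Phi\otimes\overline{\Phi'}$ into a Schwartz function $\Psi(s,w)$. Unfolding again gives
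\begin{equation}\label{eq:double}
\int_\A\int_{V_0(\A)}f^\natural(g\,h_q(w)h_x(sy^*))\,\Psi(s,w)\,dw\,ds.
\end{equation}
Here $f^\natural$ is the coefficient of $f$ along $z_q$ and $\{h_p(v)\mid v\perp p,q\}$. Its character is trivial on $z_q$ and equals $\psi(\pair{v,b})$ on $h_p(v)$, for a vector $b\perp p,V_0$ with $\pair{q,b}\neq0$.

Integration over the second group gives $\sum_{t\in F}f_{p,b+tq}$, and $z_q(F)$ permutes these terms simply transitively. Hence
\[
f^\natural(g)=\int_\A f_{p,b}(z_q(t)g)\,dt.
\]
By (1) in odd degree, \eqref{eq:double} lies in $\cE_{m-1}$ and is factorizable. If it always vanished, then $f^\natural(1)=0$ for all $f$. Replacing $f$ by $h_p(t'b)f$ multiplies the last integrand by $\psi(2\pair{q,b}^2tt')$. Fourier inversion would then give $f_{p,b}(1)=0$ for all $f$, contrary to (1).
\end{proof}

We may now iterate. For $f\in\cE_m$ and a frame $(a_1,b_1,\dots,a_r,b_r)$ spanning $X$, with $2r<m$, put
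\[
f[a_1,b_1;\dots;a_r,b_r]=(\cdots(f_{a_1,b_1})\cdots)_{a_r,b_r}.
\]
It depends on $a_i$ and $b_i$ only modulo the preceding pairs. Lemma~\ref{lem:small} gives the following rule.
\begin{enumerate}
\item[(E)] Let $u\in P(X)(\A)$ be upper unitriangular on the frame and trivial on $V_X$. Left translation by $u$ multiplies $f[a_1,b_1;\dots;a_r,b_r]$ by $\psi(t_1+\dots+t_r)$, where $t_i$ is the coefficient of $a_i$ in $ub_i$.
\end{enumerate}

\begin{lem}\label{lem:swap}
Let $m\geq5$, $f\in\cE_m$, and let $(a,b,c,d)$ be a frame spanning $X$. For $q=q_cc+q_dd$ with $q_c,q_d\in\A$, let $n(q)\in P(X)(\A)$ be trivial on $V_X$, fix $a,c,d$, and send $b$ to $b+q$. Then, for $t\in F$,
\[
\int_{\A^2}f[a,b;c,d](n(q)g)\,\psi(tq_d)\,dq=f[c,d+ta;a,b](g).
\]
\end{lem}

\begin{proof}
Let $f_X$ be the constant term along $U(X)$. Consider the group of $u\in\GL(X)$ with
\[
ua=a,\qquad uc=c,\qquad ud=d+s_1c,\qquad ub=b+s_2a+q_cc+q_dd.
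\]
We integrate $f_X(ug)$ against the character $\psi(tq_d-s_1-s_2)$ over its adelic quotient in two ways.

Integration over $s_2$ gives the sum of the $f_{a,b+q}=f_{a,b}(n(-q)\,\cdot\,)$ over rational $q$, averaged over $[U(X)]$. This sum unfolds the integral over $q$. Integration over $s_1$ then gives the left side.

Integration over $s_1$ and $q_c$ gives instead the sum of the $f_{c,d+sa}$ over $s\in F$, averaged over $[U(X)]$. Integration over $s_2$ turns it into $\sum_sf[c,d+sa;a,b]$. By (E), the element $n(q_dd)$ acts on the term indexed by $s$ as $\psi(-sq_d)$. Only $s=t$ survives.
\end{proof}

\subsection{A Siegel--Weil identity in degree three}

Let $V=V_1\oplus V_2$ with $\dim V_i=2i$, and let $Q\subset V_2$ be Lagrangian. Let $I(s)$ be the representation of $\Mp(V_2)(\A)$ induced from $\chi_\omega^{-1}\tau|\det|^s$ on $P(Q)$, and let $E(\,\cdot\,,s)$ be the associated Eisenstein series. For $f\in\cE_3$ and $\varphi\in\sigma$, put
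\[
f_\varphi(g)=\int_{[\Sp(V_1)]}f_{U(Q)}(hg)\overline{\varphi(h)}\,dh,
\]
where the constant term is taken in $\Sp(V)$. The square roots of the modulus characters of $P(Q)$ in $\Sp(V)$ and $\Sp(V_2)$ are $|\det|^{5/2}$ and $|\det|^{3/2}$. Thus $f_\varphi\in I(0)$ by Proposition~\ref{prop:odd}, and $f_\varphi$ is not always zero.

\begin{prop}\label{prop:SW}
For $g\in\Mp(V_2)(\A)$,
\[
\int_{[\Sp(V_1)]}f(hg)\overline{\varphi(h)}\,dh=\tfrac12E(f_\varphi,0)(g).
\]
\end{prop}

\begin{proof}
Call the left side $Y(g)$, and let $(c,d)$ be a basis of $Q$. For $b\in\{0,d\}$, Fourier expansion gives
\[
Y_{c,b}(g)=\int_{[\Sp(V_1)]}\sum_{u\in V_1}f_{c,b+u}(hg)\overline{\varphi(h)}\,dh.
\]
The vectors $u\neq0$ form one orbit, with stabilizer $z_u(F)$. If $b=0$, then $f_{c,u}$ is invariant under $z_u(\A)$, so this orbit contributes zero by the cuspidality of $\varphi$. Also $f_{c,0}=0$. Hence $Y_{c,0}=0$.

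If $b=d$, then $z_u$ and $z_d$ act in the same way on $f_{c,d+u}$. After integration over $[z_d]$, the nonzero orbit again contributes zero. The Siegel constant term of $Y$ and the function $f_\varphi$ are therefore cuspidal on $\GL(Q)$ with the same Whittaker function. Hence they are equal.

Let $f'\in I(0)$, extended to a flat section, and let $\Lambda^T$ be the truncation operator. For large real $s$, unfolding $\Lambda^TE(f',s)$ gives
\[
\int_{[\Sp(V_2)]}Y\,\overline{\Lambda^TE(f',s)}\,dg=\frac{e^{sT}\pair{f_\varphi,f'}-e^{-sT}\pair{f_\varphi,M(s)f'}}{s},
\]
with a suitable normalization of the pairing. The left side continues analytically to $s=0$. Since $M(0)$ is self-adjoint, it follows that $M(0)f_\varphi=f_\varphi$. Thus $Y-\frac12E(f_\varphi,0)$ is cuspidal.

If it were nonzero, $Y$ would pair nontrivially with an irreducible cuspidal representation $\rho$ of $\Mp_4(\A)$. At almost all places $\sigma_v\boxtimes\rho_v$ would be a quotient of $D_3$. By (M) this determines $\rho_v$, and the nonzero map $f\mapsto f_\varphi$ shows that $\rho_v$ is a constituent of $I_v(0)$. The transfer of $\rho$ to $\GL_4$ would then be the sum of two copies of one cuspidal representation. This is impossible, because the parameters in the discrete spectrum of $\Mp_4$ are multiplicity-free \cite[Theorem~1.1]{GI}.
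\end{proof}

\section{Periods of the kernel}\label{sec:periods}

Let $W'$ be a second copy of $W$, with frame $\bw=(w_1,\dots,w_n)$. Put $G'=\Sp(W')$ and $\cK=\cK_{2n}$. We regard $K\in\cK$ as a function on $\Sp(W\oplus W')(\A)$, which contains $G(\A)\times G'(\A)$. From now on $N=R(\bw)$, and $\psi_N(u)=\psi(t-\lambda(u))$ if $u$ maps to $z_{w_n}(t)$ in the Jacobi group of $w_n$.

\subsection{Unfolding}

Let $(V',V'',\varepsilon)$ be $(W,W',1)$ or $(W',W,-1)$. Let $\bx=(x_1,\dots,x_r)$ be a frame in $V'$, with $r\geq1$. On the inverse image of $z_{x_r}$ in $R(\bx)\subset\Sp(V')$, consider the character $\psi(t+\varepsilon\lambda)$, where $z_{x_r}(t)$ is the image. Let $K^\bx$ be the corresponding Fourier coefficient. For a frame $\bu=(u_1,\dots,u_{r-1})$ in $V''$, put
\[
K^{\bx,\bu}=K[x_1,\varepsilon(x_2-u_1);\dots;x_{r-1},\varepsilon(x_r-u_{r-1})]^{x_r}.
\]

\begin{lem}\label{lem:unfold}
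We have $K^\bx(g)=\sum_\gamma K^{\bx,\bu}(\gamma g)$, where $\gamma$ runs over $R(\bu)(F)\backslash\Sp(V'')(F)$.
\end{lem}

\begin{proof}
We integrate successively over the Heisenberg groups of $x_1,\dots,x_{r-1}$ in the successive reductions of $V'$, and finally over $z_{x_r}$. Suppose that $i$ steps have given the terms $K[x_1,\varepsilon(x_2-u_1);\dots;x_i,\varepsilon(x_{i+1}-u_i)]$. Let $X_i$ be the span of the vectors in the bracket.

If $u_i$ lies in the span of $u_1,\dots,u_{i-1}$, then $x_{i+1}\in X_i$. By (E) the next group acts trivially on this term, while its character is nontrivial. The term therefore contributes zero.

Otherwise the Heisenberg group of $x_{i+1}$ in $(W\oplus W')_{X_i}$ lies over
\[
V'_{(x_1,\dots,x_{i+1})}\oplus V''_{(u_1,\dots,u_i)}.
\]
If $i+1<r$, the next integration is over the part above the first summand. Fourier expansion along the second summand gives the terms with one more pair, indexed by $u_{i+1}\in V''_{(u_1,\dots,u_i)}$. We end with a sum over frames modulo unitriangular changes of basis, and these form one orbit under $\Sp(V'')(F)$.
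\end{proof}

The groups $R(\bx)$ and $R(\bu)$ act on $(W\oplus W')_{X_{r-1}}$ through the Jacobi group of $x_r$. Since $u_i\equiv x_{i+1}$ modulo $X_i$, rule (E) shows that they act on $K^{\bx,\bu}$ through that Jacobi group, with the additional characters $\psi(\varepsilon\lambda)$ and $\psi(-\varepsilon\lambda)$ respectively. We use two instances.

First take $\bx=\bw$ and $\bu=\be$. By Proposition~\ref{prop:steps}, for $g\in G(\A)$ the function
\[
A_K(g):r\longmapsto K^{\bw,\be}(rg)\qquad(r\in R(\A))
\]
lies in $\sigma\otimes\nu$. We have $A_K(rg)=rA_K(g)$, and the map $K\mapsto A_K(1)$ is nonzero and factorizable. Lemma~\ref{lem:unfold} gives
\begin{equation}\label{eq:A}
\int_{[N]}K(g,u)\overline{\psi_N(u)}\,du=\sum_{\gamma\in R(F)\backslash G(F)}A_K(\gamma g)(1).
\end{equation}

Next take $\bx=\be$ and $\bu=(w_3,\dots,w_n)$. Put $R'=R(\bu)$, $V_1=W_\be$, $V_2=W'_\bu$ and $Q=Fw_1+Fw_2$. For $g\in G'(\A)$, the function $K^{\be,\bu}(\,\cdot\,g)$ on the Jacobi group lies in $\cE_3\otimes\omega_1\otimes\omega_2$, where $\omega_i$ is the Weil representation for $V_i$. Let $\nu'$ be $\omega_2$, pulled back to $R'$ and twisted by $\psi(-\lambda)$. For $\xi=\varphi\otimes\Phi\in\sigma\otimes\nu$, apply the map
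\[
f\otimes\Phi_1\otimes\Phi_2\longmapsto\pair{\Phi_1,\Phi}\,f_\varphi\otimes\Phi_2.
\]
We obtain a vector $B_{K,\xi}(g)\in I(0)\otimes\nu'$ with $B_{K,\xi}(rg)=rB_{K,\xi}(g)$ for $r\in R'(\A)$. For $\eta=f\otimes\Phi\in I(s)\otimes\nu'$, let $\mathbf E(\eta,s)$ be the function $E(f,s)\theta(\Phi)\psi(-\lambda)$ on $[R']$. Lemma~\ref{lem:unfold} and Proposition~\ref{prop:SW} give
\begin{equation}\label{eq:B}
\int_{[R]}K(r,g)\overline{\xi(r)}\,dr=\frac12\sum_{\gamma\in R'(F)\backslash G'(F)}\mathbf E(B_{K,\xi}(\gamma g),0)(1).
\end{equation}

Fix a finite set $S$ containing the places that are not good, and so large that $A_K\neq0$ for some $K$ spherical outside $S$. Unless stated otherwise, all vectors are spherical outside $S$. We write $\bK$ for the standard maximal compact subgroup of $G$ or $G'$ over the places under consideration.

Let $T$ be the torus that multiplies $u_i$ by $t_i$, so that $\Sp(V'')=R(\bu)T\bK$. A smooth $R(\bu)$-equivariant function is a \emph{Schwartz section} if it is compactly supported modulo $R(\bu)$ at finite places, and if every seminorm of each of its right derivatives decreases rapidly on $T\bK$.

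\begin{lem}\label{lem:schwartz}
The restrictions of $A_K$ to $G_S$ and of $B_{K,\xi}$ to $G'_S$ are Schwartz sections, with values spherical outside $S$. At $v\notin S$, the functions $A_K$ and $B_{K,\xi}$ are supported on $R(F_v)\bK_v$ and $R'(F_v)\bK_v$ respectively.
\end{lem}

\begin{proof}
The values are fixed by the integral points of the Jacobi group at $v\notin S$, and so they are spherical there. The rest is trivial for $r=1$. For $r\geq2$, the root subgroups
\[
h_{x_1}(su_1^*),\qquad u_{i+1}\mapsto u_{i+1}+su_i,\qquad z_{u_{r-1}}(s)
\]
act on $K^{\bx,\bu}$ on the left by nontrivial characters. The torus $T$ scales them by $t_1^{-1}$, $t_i/t_{i+1}$ and $t_{r-1}^2$. At an archimedean place, differentiating $K$ along these subgroups gives rapid decay whenever one of these quantities is large. At a finite place they are bounded on the support, and they are bounded by $1$ if $v\notin S$. The assertions follow from the relation $t_1^{-2}\prod_i(t_i/t_{i+1})^2\,t_{r-1}^2=1$.
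\end{proof}

\begin{lem}\label{lem:nonzero}
Let $\rho$ be an irreducible unitary representation of $G_S$. Let $\ell$ be a nonzero continuous $R_S$-invariant sesquilinear form on $(\sigma\otimes\nu)_S\times\rho$. There are $\varphi\in\rho$ and $K$ with
\[
\int_{R_S\backslash G_S}\ell(A_K(g),g\varphi)\,dg\neq0.
\]
They may be taken finite under $\bK$ and $\bK\times\bK$ respectively.
\end{lem}

\begin{proof}
Put $R_i=R(e_1,\dots,e_i)_S$. Fix $\varphi$, and suppose that the integral over $R_S\backslash R_{i-1}$ vanishes for all $K$. Let $v\in W(F_S)$ be orthogonal to $e_1,\dots,e_{i-1}$. By (E), replacing $K$ by $h_{w_i}(v)K$ multiplies the integrand by $\psi(\pair{v,g^{-1}e_i})$. The map $g\mapsto g^{-1}e_i$ identifies $R_i\backslash R_{i-1}$ with an open subset of $W_{(e_1,\dots,e_{i-1})}(F_S)$. By the injectivity of the Fourier transform, the integral over $R_S\backslash R_i$ vanishes for all $K$.

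If the lemma failed, induction would give $\ell(A_K(1),\varphi)=0$ for all $K$ and $\varphi$. The vectors $A_K(1)$ span a dense subspace of the irreducible representation $(\sigma\otimes\nu)_S$, so $\ell=0$. The last assertion follows by continuity.
\end{proof}

\subsection{The Rankin--Selberg integral}

Put $(c,d)=(w_1,-w_2)$ and $N_0=N\cap R'$. For $f\in I(s)$, let $f_{c,d}$ be its Whittaker coefficient on $\GL(Q)$, as above. If $n>2$, put $y_0=0$. If $n=2$, define $y_0\in Q^*$ by $\pair{y_0,c}=0$ and $\pair{y_0,d}=-1$. The functional
\[
\ev(f\otimes\Phi)=f_{c,d}(1)\,\Phi[y_0]
\]
on $I(s)\otimes\nu'$ transforms under $N_0(\A)$ by $\psi_N$.

We recall the integral of Ginzburg, Rallis and Soudry for $\Sp_{2n}\times\GL_2$; see \cite{GRS} and \cite[Chapter~3]{GRSbook}. For a cusp form $\varphi$ on $G'(\A)$ and $\Re(s)\gg0$, it unfolds as
\begin{equation}\label{eq:GRS}
\int_{[R']}\mathbf E(\eta,s)(r)\overline{\varphi(r)}\,dr=\int_{N_0(\A)\backslash R'(\A)}\ev(r\eta)\overline{\cW_\varphi(r)}\,dr.
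\end{equation}
Let $\varphi$ lie in an irreducible representation $\rho$. At an unramified place, normalize the integrand to be $1$ at the identity and give the integral points volume one. The local factor is then
\begin{equation}\label{eq:unram}
L(s+1/2,\rho_v\times\tau_v)/L(2s+1,\tau_v,\Ad).
\end{equation}

Put $b_{K,\xi}(g)=\ev(B_{K,\xi}(g))$. The next identity connects \eqref{eq:A} and \eqref{eq:B}.

\begin{prop}\label{prop:geom}
We have
\[
\int_{N_{0,S}\backslash N_S}b_{K,\xi}(u)\overline{\psi_N(u)}\,du=\pair{A_K(1),\xi}.
\]
\end{prop}

\begin{proof}
Since $w_{i+1}\equiv e_i$ modulo the first $i$ pairs, the definition of $A_K$ gives
\begin{equation}\label{eq:chainA}
\pair{A_K(1),\xi}=\bigl\langle K[c,d+e_1;\,e_1,e_2-w_3;\dots;e_{n-2},e_{n-1}-w_n]^{e_{n-1}},\ \xi\bigr\rangle.
\end{equation}
If $n=2$, then $N_0=N$, and $h_{e_1}(y_0)^{-1}$ sends $(c,d)$ to $(c,d+e_1)$. Lemma~\ref{lem:tower} shows that $b_{K,\xi}(1)$ equals \eqref{eq:chainA}.

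Let $n>2$. Lemma~\ref{lem:tower} now gives
\begin{equation}\label{eq:chainB}
b_{K,\xi}(g)=\bigl\langle K[e_1,e_2-w_3;\dots;e_{n-2},e_{n-1}-w_n;\,c,d]^{e_{n-1}}(\,\cdot\,g),\ \xi\bigr\rangle.
\end{equation}
The quotient $N_0\backslash N$ is represented by the elements $n(q_1,\dots,q_{n-2})$ of the Siegel Levi subgroup that fix $Q$ pointwise and send $w_{i+2}$ to $w_{i+2}-q_i$, with $q_i\in Q$. On such an element $\overline{\psi_N}$ equals $\psi(q_{1,d})$, where $q_{1,d}$ is the coefficient of $d$ in $q_1$. By Lemma~\ref{lem:schwartz}, the integrand decreases rapidly in the $q_i$, and at $v\notin S$ it is supported on integral $q_i$. We may therefore integrate over the adeles.

Integrate first over $q_{n-2}$, then over $q_{n-3}$, and so on. By Lemma~\ref{lem:swap}, the integration over $q_i$ moves the pair $(c,d)$ in front of the pair $(e_i,e_{i+1}-w_{i+2})$. It commutes with the Fourier coefficients taken later in the chain, by (E). We apply the lemma with $t=0$ for $i>1$ and with $t=1$ for $i=1$. This turns \eqref{eq:chainB} into \eqref{eq:chainA}.
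\end{proof}

\subsection{Cuspidality}

For a cusp form $\varphi$, define the Miyawaki lifts
\[
\cM_K\varphi(g')=\int_{[G]}K(g,g')\overline{\varphi(g)}\,dg,\qquad
\cM'_K\varphi(g)=\int_{[G']}K(g,g')\overline{\varphi(g')}\,dg'.
\]

\begin{lem}\label{lem:cusp}
Let $\varphi$ lie in an irreducible cuspidal representation $\rho$ with generic parameter. Then $\cM_K\varphi$ and $\cM'_K\varphi$ are cusp forms nearly equivalent to $\rho$.
\end{lem}

\begin{proof}
The exponents of $\rho_v$ are less than $1/2$. By (M), the automorphic function $f=\cM_K\varphi$ is a Hecke eigenfunction outside $S$, with the eigenvalues of $\rho$.

Suppose that $f$ is not cuspidal. By \cite[I.3.7]{MW}, after translating $f$ by $G'_S$, there are a proper parabolic subgroup $P$ with Levi subgroup $M$ and a form $\varphi_M$ in an irreducible cuspidal representation $\rho_M$ such that
\[
u(a)=\int_{M(F)\backslash M(\A)^1}f_P(am)\overline{\varphi_M(m)}\,dm
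\]
is a nonzero function on $M(\A)/M(\A)^1\simeq\mathbb R^l$. We may take $\varphi_M$ spherical outside $S$. For $v\notin S$, the spherical Hecke algebra of $M(F_v)$ is finite over that of $G(F_v)$. In each coordinate, $u$ therefore satisfies a linear recurrence whose step is a rational multiple of $\log q_v$. Two places of different residue characteristic give incommensurable steps, and this forces $u$ to be an exponential polynomial.

Consequently $\rho$ has the Hecke eigenvalues of a representation induced from a twist of $\rho_M$. Its transfer then contains $\rho_1\boxplus\rho_1^\vee$ for some cuspidal $\rho_1$. By \cite{JS}, this is impossible for a sum of distinct self-dual cuspidal representations. The same proof applies to $\cM'_K\varphi$.
\end{proof}

\section{Local relative characters}\label{sec:local}

\subsection{Convergence and Plancherel formulas}\label{ss:conv}

Let $\Xi$ be Harish-Chandra's function, and let $\varsigma(g)=1+\log\|g\|$. Let $\mathcal C^w$ be the weak Schwartz space of $G_S$. It consists of the smooth functions whose left and right derivatives are all $O(\Xi\varsigma^d)$ for some $d$, and it contains the matrix coefficients of tempered representations.

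\begin{lem}\label{lem:conv}
Let $v$ be any place, $d\geq0$, and $\xi_1,\xi_2\in(\sigma\otimes\nu)_v$. Write $x(r)=(\lambda_1(r),\dots,\lambda_{n-2}(r))$. Then
\[
\int_{R(F_v)}\Xi(r)\varsigma(r)^d\,|\pair{r\xi_1,\xi_2}|\,(1+|x(r)|)^{-1}\,dr
\]
is bounded by a product of continuous seminorms of $\xi_1$ and $\xi_2$.
\end{lem}

\begin{proof}
Write $r=uh$ with $u\in U$ and $h\in\SL_2$. Let $w\in V_1$ be the image of $u$ in the Heisenberg group modulo its center. Let $\mathrm{diag}(y,y^{-1})$, with $|y|\geq1$, be the Cartan component of $h$. The Schr\"odinger model gives
\[
|\pair{\omega(uh)\Phi_1,\Phi_2}|\ll|y|^{-1/2}(1+|w|/|y|)^{-1}.
\]
Since $\sigma_v$ is tempered, $|\pair{uh\xi_1,\xi_2}|\ll|y|^{-3/2+2\kappa}(1+|w|)^{-\kappa}$ for $0<\kappa<1$.

There are $d_0$ and $\epsilon>0$ such that
\[
\int_U\Xi(uh)\varsigma(uh)^{-d_0}\,du\ll|y|^{-1}\varsigma(h),\qquad
\int_U\frac{\Xi(u)e^{\epsilon\varsigma(u)}}{1+|x|+|w|}\,du<\infty.
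\]
The first estimate is Harish-Chandra's. The second follows from \cite[Appendix~B.3]{BP}, which proves it for a maximal unipotent subgroup with a generic linear form in the denominator; restrict that integral to the product of $U$ and a compact subset of the remaining root subgroup. We have $\Xi(uh)\ll|y|^C\Xi(u)$. H\"older's inequality with weights $1-\kappa$ and $\kappa$ therefore gives
\[
\int_U\Xi(uh)\varsigma(uh)^d(1+|x|+|w|)^{-\kappa}\,du\ll|y|^{-1+C'\kappa}.
\]
The Haar measure on $\SL_2$ is $O(|y|^2\,d^\times y)$. The remaining integral $\int_{|y|\geq1}|y|^{-1/2+(C'+2)\kappa}\,d^\times y$ converges for small $\kappa$.
\end{proof}

For $f\in\mathcal C^w$, integrate $f(r)\overline{\pair{r\xi_1,\xi_2}}\psi(\lambda(r))$ over the fibers of $x$. By Lemma~\ref{lem:conv}, this gives a tempered distribution on $F_S^{n-2}$. The torus that scales $e_1,\dots,e_{n-2}$ acts smoothly on $f$ by conjugation. It scales the $\lambda_i$ independently and acts trivially on the Jacobi group. The Fourier transform of the distribution is therefore smooth on the set of generic characters. Its value at $\psi(-\lambda)$ is the regularized integral in \eqref{eq:alpha}, as defined in \cite{Xue}. It is continuous in $f$, $\xi_1$ and $\xi_2$.

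For an irreducible tempered representation $\rho$ of $G_S$, write $\alpha_\rho$ for the form \eqref{eq:alpha}. The space of $R_S$-invariant sesquilinear forms on $\rho\times(\sigma\otimes\nu)_S$ has dimension at most one \cite{GGP,Sun,LS}, and $\alpha_\rho(\varphi,\varphi;\xi,\xi)\geq0$ by \cite{Xue}.

In the same way, $f\mapsto\int^*_{N_S}f(u\,\cdot\,)\overline{\psi_N(u)}\,du$ maps $\mathcal C^w$ continuously to the space of \emph{tempered Whittaker functions} \cite[\S~2.14]{BPpl}. These are the smooth $\psi_N$-equivariant functions whose right derivatives are $O(\delta(t)^{1/2}\varsigma(t)^d)$ on $t\bK$, for $t$ in the maximal torus. Here $\delta$ is the modulus character of the Borel subgroup.

\begin{lem}\label{lem:zeta}
For $\Re(s)>-1/2$, the integral $\int_{N_{0,S}\backslash R'_S}\ev(r\eta)\overline{\cW(r)}\,dr$ converges absolutely and is holomorphic in $s$. It is continuous in $\eta\in(I(s)\otimes\nu')_S$ and in the tempered Whittaker function $\cW$.
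\end{lem}

\begin{proof}
Write $r=tyk$. Here $t=\mathrm{diag}(t_1,t_2)\in\GL(Q)$, the element $k$ lies in the maximal compact subgroup of $\Sp(V_2)$, and $y$ lies in the unipotent group $\mathrm{Hom}(Q,Fw_3+\dots+Fw_n)$, with rows $y_3,\dots,y_n$. The measure is $\delta_2(t)^{-1}|t_1t_2|^{2-n}\,dt\,dy\,dk$, where $\delta_2$ is the modulus character for $\Sp(V_2)$. We have $\delta(t)^{1/2}=\delta_2(t)^{1/2}|t_1t_2|^{n-2}$.

Let $n>2$. Since $\tau$ is tempered, $\ev(tyk\eta)$ is bounded by $\delta_2(t)^{1/2}|t_1t_2|^{1/2+\Re(s)}\varsigma(t)^d$ times a Schwartz function of $y_n$. The function $\cW(tyk)$ decreases rapidly in the other rows. Indeed, if the rows after $y_j$ are absorbed into $\cW$, right translation by $w_{j+1}\mapsto w_{j+1}+q$, with $q\in Q$, multiplies $\cW(ty)$ by $\psi(-y_j(q))$. One applies this for $j=n-1,\dots,3$. Equivariance under $N$ also gives rapid decay for large $t_1/t_2$ and large $t_2$.

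If $n=2$, there is no $y$, and the decay in $t$ is the same. In both cases the integral is bounded by
\[
\int|t_1t_2|^{1/2+\Re(s)}\varsigma(t)^{d'}(1+|t_1/t_2|)^{-M}(1+|t_2|)^{-M}\,dt
\]
at each place, with $M$ arbitrary. This converges for $\Re(s)>-1/2$.
\end{proof}

Let $\rho$ be a tempered representation of $G_S\simeq G'_S$ of finite length. Let $A$ and $B$ be $\bK$-finite Schwartz sections with values in $(\sigma\otimes\nu)_S$ and $(I(0)\otimes\nu')_S$. Define
\begin{align*}
\cJ_\rho(A,\xi)&=\sum_\varphi\int_{R_S\backslash G_S}\alpha_\rho(\varphi,g\varphi;\xi,A(g))\,dg,\\
\cI_\rho(B)&=\sum_\varphi\int_{N_{0,S}\backslash G'_S}\ev(B(g))\,\overline{\int^*_{N_S}\pair{ug\varphi,\varphi}\overline{\psi_N(u)}\,du}\;dg.
\end{align*}
The sums run over an orthonormal basis of $\rho$ adapted to the $\bK$-types, and they are finite. If $\rho$ is irreducible and not $\psi_N$-generic, then $\cI_\rho=0$.

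\begin{prop}\label{prop:planch}
Both expressions are continuous in $\rho$ along unitarily induced families, and
\[
\int\cJ_\rho(A,\xi)\,d\mu(\rho)=\pair{A(1),\xi},\qquad
\int\cI_\rho(B)\,d\mu(\rho)=\int_{N_{0,S}\backslash N_S}\ev(B(u))\overline{\psi_N(u)}\,du.
\]
The integrals on the left converge absolutely.
\end{prop}

\begin{proof}
For a Schwartz function $h$ on $G_S$, put $h_\rho(x)=\mathrm{tr}\int h(g)\rho(g^{-1}x)\,dg$. The function $h_\rho$ varies continuously in $\mathcal C^w$, and $h=\int h_\rho\,d\mu(\rho)$ with absolute convergence in that space \cite[\S~2.6]{BP}.

Every Schwartz section is the average over $R_S$, or over $R'_S$, of a vector-valued Schwartz function on the group. By continuity we may thus assume that
\[
A(g)=\int_{R_S}h(rg)\,r^{-1}\xi'\,dr,\qquad B(g)=\int_{R'_S}h(rg)\,r^{-1}\eta\,dr.
\]
Unfolding gives
\[
\cJ_\rho(A,\xi)=\int^*_{R_S}h_\rho(r)\pair{\xi',r\xi}\,dr,\qquad
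\cI_\rho(B)=\int_{N_{0,S}\backslash R'_S}\ev(r\eta)\int^*_{N_S}h_\rho(r^{-1}u)\overline{\psi_N(u)}\,du\,dr.
\]
By Lemmas~\ref{lem:conv} and~\ref{lem:zeta}, these are continuous linear forms in $h_\rho\in\mathcal C^w$. Integration over $\rho$ replaces $h_\rho$ by $h$, which gives the two formulas.
\end{proof}

\subsection{Globalization}

A tempered parameter $\phi$ of $G_S$ is in \emph{general position} if, at each $v\in S$, it has the form $\phi_0\oplus\bigoplus_i(\phi_i\oplus\phi_i^\vee)$, where $\phi_0$ is discrete and the $\phi_i,\phi_i^\vee$ are irreducible and pairwise inequivalent. The members of its packet are then irreducible representations $\Ind\,\delta_s$, where $\delta$ is a discrete series representation of a Levi subgroup and $s$ is a unitary unramified twist. Almost every parameter is in general position.

\begin{lem}\label{lem:glob}
Let $\rho=\Ind\,\delta_s$ be tempered and in general position, with $\alpha_\rho\neq0$. There are a finite set $S_1\supset S$ and irreducible cuspidal representations $\rho_j$ of $G(\A)$ with the following properties.
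\begin{enumerate}
\item The parameter of $\rho_j$ is generic.
\item The period $\cP$ is nonzero on vectors of $\rho_j$ and $\sigma\otimes\nu$ that are spherical outside $S_1$.
\item We have $\rho_{j,S}=\Ind\,\delta_{s_j}$, where $s_j$ is unitary and $s_j\to s$.
\end{enumerate}
\end{lem}

\begin{proof}
For a finite set of places $\Sigma$, let $L^2_\Sigma$ be the unitary representation of $G_\Sigma$ induced from $(\sigma\otimes\nu)_\Sigma$. The first formula of Proposition~\ref{prop:planch} holds for any $\Sigma$. Together with the positivity of $\alpha$, it shows that $L^2_\Sigma$ is the direct integral of the tempered representations with $\alpha\neq0$. This condition is open in induced families. Hence $\rho$ is weakly contained in $L_S^2$.

Choose three places $v_0,v_1,v_2$ outside $S$, and put $S_1=S\cup\{v_0,v_1,v_2\}$. At $v_0$, a generic supercuspidal representation has a nonzero invariant pairing with $(\sigma\otimes\nu)_{v_0}$, given by the local integral of \cite{GRS} for $\Sp_{2n}\times\GL_1$. We can therefore choose a nonzero compactly supported section at $v_0$ in a supercuspidal Bernstein component. At $v_2$, choose a tempered spherical representation $\rho'$ weakly contained in $L^2_{\{v_2\}}$.

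At $v_1$, let $\bK(i)$ be the principal congruence subgroup of level $i$. Take the $\bK(i)$-invariant section supported on $R(F_{v_1})\bK(i)$ whose value at $1$ is spherical. Outside $S_1$, take the same section with $i=0$. Together with a compactly supported section $a$ over $S\cup\{v_2\}$, these define a global section $a_i$. Put
\[
P_i(g)=\sum_{\gamma\in R(F)\backslash G(F)}a_i(\gamma g)(1).
\]
Since $R\backslash G$ is quasi-affine, the sum is locally finite, and the sum of the absolute values has moderate growth. The choice at $v_0$ makes $P_i$ a cusp form.

Unfold $\pair{gP_i,P_i}$ for $g\in G_{S\cup\{v_2\}}$, and divide by the volume of $R(F_{v_1})\backslash R(F_{v_1})\bK(i)$. The terms with $\gamma\notin R(F)$ tend to zero pointwise as $i\to\infty$. They are dominated by the terms for $i=0$, which are integrable because $\sigma$ is cuspidal. The limit is thus a fixed positive multiple of $\pair{ga,a}$. It follows that $\rho\otimes\rho'$ is weakly contained in the span of these Poincar\'e series. Hence there are cuspidal representations $\rho_j$ satisfying (2) such that $\rho_{j,S}\otimes\rho_{j,v_2}\to\rho\otimes\rho'$ in the Fell topology.

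The Satake parameters at $v_2$ tend to a unitary one, so (1) holds for large $j$. Let $v\in S$. By (A1) and the bounds toward the Ramanujan conjecture \cite[Proposition~3.3]{MS}, the representation $\rho_{j,v}$ is a subquotient of $\Ind\,\delta'_{s'_j}$, where $\delta'$ is a discrete series representation and
\[
|\Re(s'_j)|\leq\frac12-\frac1{(2n+1)^2+1}
\]
in each coordinate. The $\rho_{j,v}$ contain a fixed $\bK$-type and have bounded infinitesimal characters. Passing to a subsequence, we may assume that $\delta'$ is fixed and $s'_j\to s'$.

Then $\rho_v$ is a subquotient of $\Ind\,\delta'_{s'}$. Otherwise some $\bK$-finite test function $h$ would annihilate $\Ind\,\delta'_{s'}$ but not $\rho_v$. The eigenvalues of $\rho_{j,v}(h^**h)$ would tend to zero, contrary to Fell convergence.

The real exponents of the infinitesimal character, or of the cuspidal support, of a tempered representation lie in $\frac12\Z$; see \cite{Xu} for the $p$-adic case. Hence $\Re(s')=0$, and $\delta'_{s'}$ is conjugate to the inducing datum of $\rho_v$. Finally, the parameter of $\rho_{j,v}$ is that of a unitary representation of $\GL_{2n+1}(F_v)$, so it is stable under Hermitian duality. By general position, this duality fixes each of its summands when $j$ is large. Thus $\Re(s'_j)=0$, which proves (3).
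\end{proof}

Let $\cH$ be the algebra of $\bK$-finite functions in $C_c^\infty(G'_S)$, acting on $K$ through the second factor. From now on $K$ is $\bK\times\bK$-finite.

\begin{prop}\label{prop:factor}
Let $\phi$ be in general position and $\rho\in\Pi(\phi)$. If $h\in\cH$ and $\pi_\phi^\circ(h)=0$, then $\cJ_\rho(A_{hK},\xi)=0$ for all $K$ and $\xi$.
\end{prop}

\begin{proof}
We may assume that $\alpha_\rho\neq0$. Take $\rho_j$ as in Lemma~\ref{lem:glob}, and let $\phi_j$ be the parameter of $\rho_{j,S}$. For large $j$ we have $\alpha_{\rho_{j,S}}\neq0$. By local multiplicity one, $\cP\otimes\overline\cP$ on $\rho_j$ is the product of $\alpha_{\rho_{j,S}}$ and a nonzero form at the places of $S_1\setminus S$.

Recall that $K\mapsto A_K$ is factorizable. By \eqref{eq:A}, and Lemmas~\ref{lem:schwartz} and~\ref{lem:nonzero} applied to $S_1$, there are vectors $K'$ and $\xi'$ at the places of $S_1\setminus S$, and $c_j\neq0$, such that
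\[
\sum_\varphi\cP(\varphi,\xi\otimes\xi')\,\cW_{\cM_{K\otimes K'}\varphi}(1)=c_j\,\cJ_{\rho_{j,S}}(A_K,\xi)
\]
for all $K$ and $\xi$. Here $\varphi$ runs over an orthonormal basis of $\rho_j$, and $K'$, $\xi'$ replace the spherical vectors at those places. By Lemma~\ref{lem:cusp}, (A1) and (A2), the Whittaker coefficient on the left sees only constituents with $S$-component $\pi^\circ_{\phi_j}$. This proves the assertion for $\rho_{j,S}$ and $\phi_j$.

We now pass to the limit. Write $\pi^\circ_{\phi_j}=\Ind\,\delta^\circ_{s_j}$ and $\pi^\circ_\phi=\Ind\,\delta^\circ_s$ in the compact picture. Let $e$ be the projector onto finitely many $\bK$-types with $h=ehe$. As $\pi_\phi^\circ$ is irreducible, a finite-dimensional subspace $\cH_0\subset e\cH e$ maps isomorphically onto $\mathrm{End}(e\pi_\phi^\circ)$. For large $j$ it also maps isomorphically onto $\mathrm{End}(e\pi^\circ_{\phi_j})$. Hence there are $h_j\in h+\cH_0$ with $h_j\to h$ and $\pi^\circ_{\phi_j}(h_j)=0$. By Proposition~\ref{prop:planch},
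\[
\cJ_\rho(A_{hK},\xi)=\lim_j\cJ_{\rho_{j,S}}(A_{h_jK},\xi)=0.\qedhere
\]
\end{proof}

\subsection{The local identity}

\begin{thm}\label{thm:local}
For every tempered parameter $\phi$ of $G_S$ and all $K$ and $\xi$,
\[
\sum_{\rho\in\Pi(\phi)}\cJ_\rho(A_K,\xi)=\cI_{\pi^\circ_\phi}(B_{K,\xi}).
\]
\end{thm}

\begin{proof}
Fix $\xi$, and let $d_\phi(K)$ be the difference of the two sides. Propositions~\ref{prop:geom} and~\ref{prop:planch}, together with (A3), give
\begin{equation}\label{eq:total}
\int d_\phi(hK)\,d\mu(\phi)=0\qquad(h\in\cH).
\end{equation}
For $\phi$ in general position, $d_\phi(hK)$ depends only on the operator $\pi_\phi^\circ(h)$. For the term $\cI$ this follows from its definition, and for the terms $\cJ$ it is Proposition~\ref{prop:factor}.

Let $\chi(\phi)$ be the infinitesimal character of $\pi^\circ_\phi$, understood as the cuspidal support at finite places. Apply to $h$ an element of the Bernstein center at the finite places, and one of Arthur's multipliers \cite{ArthurPW} at the archimedean places. This multiplies the integrand of \eqref{eq:total} by a function of $\chi(\phi)$. On the tempered representations containing the $\bK$-types of $h$, these functions include a self-adjoint algebra of bounded continuous functions that separates infinitesimal characters. By the Stone--Weierstrass theorem, the image under $\chi$ of the finite measure $d_\phi(hK)\,d\mu(\phi)$ is zero.

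The map $\chi$ has finite fibers. Disintegrate $\mu$ along it, and let $h$ run over a countable dense subset of $\cH$. For almost every fiber we obtain
\[
\sum_{\phi\text{ in the fiber}}m_\phi\,d_\phi(hK)=0\qquad\text{for all }h\in\cH,
\]
where the conditional mass $m_\phi$ is positive for almost every $\phi$. The representations $\pi_\phi^\circ$ in a fiber are irreducible and pairwise inequivalent. By the density theorem, each term vanishes separately. Letting $hK$ tend to $K$ gives $d_\phi(K)=0$ for almost every $\phi$.

By (A2) and Proposition~\ref{prop:planch}, the function $d_\phi(K)$ is continuous along each induced family. It therefore vanishes for every tempered $\phi$.
\end{proof}

\section{Global comparison}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Enlarge $S$ so that $\pi$ is unramified outside $S$ and Theorem~\ref{thm:LMM} applies. The parameter of $\pi$ is generic. Let $\phi$ be its component at $S$, which is tempered. Consider the cusp forms that are nearly equivalent to $\pi$ and spherical outside $S$. By (A1), they form a multiplicity-free sum of members of $\Pi(\phi)$. Choose an orthonormal basis $\mathcal B$ adapted to this sum and to the $\bK$-types.

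By Lemma~\ref{lem:cusp},
\[
\sum_{\varphi\in\mathcal B}\varphi\otimes\cM_K\varphi=\sum_{\varphi\in\mathcal B}\cM'_K\varphi\otimes\varphi,
\]
since both finite sums equal the projection of $K$ onto this space in both variables. Apply $\cP(\,\cdot\,,\xi)$ in the first variable and the Whittaker integral in the second. This gives
\begin{equation}\label{eq:trace}
\sum_{\varphi\in\mathcal B}\cP(\varphi,\xi)\,\cW_{\cM_K\varphi}(1)=\sum_{\varphi\in\mathcal B}\cP(\cM'_K\varphi,\xi)\,\cW_\varphi(1).
\end{equation}

The integral points outside $S$ have volume $(\Delta^S)^{-1}$ in $G$ and $\zeta^S_F(2)^{-1}$ in $R$. By \eqref{eq:A} and Lemma~\ref{lem:schwartz}, the left side of \eqref{eq:trace} is
\begin{equation}\label{eq:left}
\frac{\zeta_F^S(2)}{\Delta^S}\sum_{\varphi\in\mathcal B}\int_{R_S\backslash G_S}\cP(\varphi,\xi)\,\overline{\cP(g\varphi,A_K(g))}\,dg.
\end{equation}

On the right side only $\varphi\in\pi^\circ$ contribute. We unfold \eqref{eq:B} and apply \eqref{eq:GRS} and \eqref{eq:unram}. Lemma~\ref{lem:zeta} allows us to evaluate at $s=0$, and we obtain
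\[
\cP(\cM'_K\varphi,\xi)=\frac1{2\Delta^S}\,\frac{L^S(1/2,\pi\times\tau)}{L^S(1,\tau,\Ad)}\int_{N_{0,S}\backslash G'_S}b_{K,\xi}(g)\overline{\cW_\varphi(g)}\,dg.
\]
By Theorems~\ref{thm:LMM} and~\ref{thm:local}, the right side of \eqref{eq:trace} is therefore
\begin{equation}\label{eq:right}
2^{-k}\cL^S\,\cI_{\pi^\circ_\phi}(B_{K,\xi})=2^{-k}\cL^S\sum_{\rho\in\Pi(\phi)}\cJ_\rho(A_K,\xi).
\end{equation}

For vectors of $\pi$ and $\sigma\otimes\nu$, put
\[
\beta(\varphi_1,\varphi_2;\xi_1,\xi_2)=\cP(\varphi_1,\xi_1)\overline{\cP(\varphi_2,\xi_2)}-\frac{2^{-k}\Delta^S\cL^S}{\zeta_F^S(2)}\,\alpha_S(\varphi_1,\varphi_2;\xi_1,\xi_2).
\]
Let a $\bK$-finite test function on $G_S$ act on $K$ through the first factor. We can choose it to act on $\pi_S$ by any $\bK$-finite operator of rank one, and by zero on the other members of $\Pi(\phi)$. The equality of \eqref{eq:left} and \eqref{eq:right} then gives
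\[
\int_{R_S\backslash G_S}\beta(\varphi_1,g\varphi_2;\xi,A_K(g))\,dg=0
\]
for all $K$, $\xi$ and all $\bK$-finite $\varphi_1,\varphi_2$. Lemma~\ref{lem:nonzero} shows that $\beta=0$.
\end{proof}

\begin{cor}
Let $\pi$ and $\sigma$ be as in Theorem~\ref{thm:main}. The period $\cP$ is nonzero on $\pi\times(\sigma\otimes\nu)$ if and only if $L(1/2,\pi\times\tau)\neq0$ and $\alpha_{\pi_v}\neq0$ for every place $v$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} for all large $S$. The local $L$-factors at $1/2$ are finite and nonzero because the representations are tempered.
\end{proof}

\section{Siegel cusp forms of degree two over \texorpdfstring{$\Q$}{Q}}\label{sec:Q}

Let $F=\Q$ and $n=2$. Let $\Psi\in S_l(\Sp_4(\Z))$ be a Hecke eigenform of even weight $l$ that is not a Saito--Kurokawa lift, and let $\pi_\Psi$ be its automorphic representation. Let $f_m\in S_{l-1/2}(\Gamma_0(4m))$ be the image of its $m$-th Fourier--Jacobi coefficient under the Eichler--Zagier map.

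For odd squarefree $m$, Paul, Pitale, Saha and Schmidt computed the local integrals attached to $\Psi$ and $f_m$. For a newform $f$ of weight $2l-2$ and level $C\mid m$, write $r_{f,m,C}$ for the explicit product of local factors in \cite[Theorem~1.1]{PPSS}. The following statements were obtained there under the refined conjecture.

\begin{cor}\label{cor:Q}
There is an absolute constant $c>0$ such that, for every odd squarefree $m$,
\[
\frac{\pair{f_m,f_m}}{\pair{\Psi,\Psi}}=\frac{c\,\pi^l}{(2l-3)\Gamma(l)}\sum_{C\mid m}\sum_f\frac{L(1/2,\pi_\Psi\times\pi_f)}{L(1,\pi_\Psi,\Ad)L(1,\pi_f,\Ad)}\,r_{f,m,C}.
\]
Here $f$ runs over the normalized newforms of weight $2l-2$ and level $C$, the $L$-functions are finite parts, and the numerator has degree ten. Under the generalized Riemann hypothesis for these $L$-functions, $\pair{f_m,f_m}\ll_{\Psi,\epsilon}m^\epsilon$.
\end{cor}

\begin{proof}
For $n=2$, Theorem~\ref{thm:main} is \cite[Conjecture~1]{PPSS} up to an absolute constant. The assertions therefore follow from the proofs of \cite[Theorem~1.1]{PPSS} and its corollary.
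\end{proof}

\begin{rem}
Let $\hat\zeta$ be the completed Riemann zeta function, and let $C_G$ be the measure constant of \cite{PPSS}. With Tamagawa measures in the Petersson products, Theorem~\ref{thm:main} gives the constant $2^{-k}\hat\zeta(2)\hat\zeta(4)C_G$. Conjecture~1 of \cite{PPSS} is displayed with one more factor $\hat\zeta(2)=\pi/6$. This affects only the value of $c$ in Corollary~\ref{cor:Q}.
\end{rem}

\end{document}
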